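\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\pa}{\partial}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{Lem}[prop]{Lemma}
\newtheorem{SubLem}[prop]{Sublemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{Rem}{Remark}

\begin{document}

\title[Ergodic Diophantine pseudo-rotations]{Ergodic Diophantine pseudo-rotations in dimension three and higher}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
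For every $n\geq 2$ and every $\alpha\in\R^n$, we construct smooth volume preserving weakly mixing pseudo-rotations of $\T^n\times[0,1]$ that agree to infinite order with the translation by $\alpha$ on the boundary and have no compact invariant set in the interior. Thus Herman's last geometric theorem and the local rigidity of Diophantine pseudo-rotations fail for volume preserving maps in every dimension larger than two. The construction is an Anosov--Katok scheme along a staircase of resonances. It applies to any compact connected manifold of dimension at least three with a non-transitive volume preserving torus action.
\end{abstract}

\maketitle

\section*{Introduction}

KAM theory for volume preserving maps produces invariant tori of codimension one. By theorems of Cheng--Sun, Herman and Xia \cite{CS,Y,X}, if the frequency curve $\Omega$ is non-degenerate, then small volume preserving perturbations of
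$$
(\theta,r)\mapsto(\theta+\Omega(r),r),\qquad (\theta,r)\in\T^n\times[0,1],
$$
have a positive measure set of invariant $n$-tori. These tori separate the phase space. Unlike the Lagrangian tori of Hamiltonian systems, they are barriers to transport in every dimension.

For $n=1$, one Diophantine frequency can take the place of the non-degeneracy condition. Herman's last geometric theorem \cite{H,FK1} states that a smooth invariant circle of a smooth area preserving map, with Diophantine rotation number, is accumulated by a positive measure set of invariant circles. The same is true of a Diophantine elliptic fixed point. In particular the map is not ergodic. Moreover, a pseudo-rotation of the disc with Diophantine angle that is close enough to the rigid rotation is smoothly conjugate to it \cite{FK1}. Whether closeness can be dropped is one of the questions in \cite{FK2}.

The Liouville case is the opposite. Fayad and Saprykina \cite{FS1} showed that on any manifold with a volume preserving circle action, every Liouville rotation is the boundary map of a weakly mixing diffeomorphism. On the disc and the annulus, the arithmetic of the boundary rotation therefore decides whether ergodicity is possible.

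Does any of this Diophantine rigidity survive for $n\geq2$? That is, must a Diophantine invariant torus of codimension one of a smooth volume preserving map be accumulated by invariant tori, or be Lyapunov stable, or at least prevent ergodicity? To our knowledge these questions have remained open for every $n\geq 2$. The closest results concern Hamiltonian flows. Eliasson, Fayad and Krikorian \cite{EFK} found smooth Diophantine Lagrangian tori that are not accumulated by a positive measure set of invariant tori, and Fayad and Saprykina \cite{FS2} found elliptic equilibria with the same property. In those examples the tori have high codimension, and the phase space is still cut by invariant hypersurfaces.

We answer all three questions in the negative, already in dimension three and arbitrarily close to the translation. Write $R_\alpha(\theta,r)=(\theta+\alpha,r)$.

\begin{definition}
A homeomorphism of $\T^n\times[0,1]$ homotopic to the identity is a \emph{pseudo-rotation with vector} $\alpha\in\R^n$ if it has a lift $F$ to $\R^n\times[0,1]$ such that $(F^N(z)-z)/N\to(\alpha,0)$ uniformly in $z$.
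\end{definition}

\begin{Main}\label{mainA}
Let $n\geq2$ and $\alpha\in\R^n$. Every $C^\infty$ neighborhood of $R_\alpha$ contains a volume preserving $C^\infty$ diffeomorphism $f$ of $\T^n\times[0,1]$ such that
\begin{enumerate}
\item $f$ has the same infinite jet as $R_\alpha$ at every point of the boundary;
\item $f$ is weakly mixing;
\item the volume is the only $f$-invariant probability measure that gives no mass to the boundary;
\item $f$ is a pseudo-rotation with vector $\alpha$.
\end{enumerate}
\end{Main}

By (3), the interior contains no non-empty compact invariant set. So the boundary tori are isolated from all other invariant tori, and every orbit accumulates on the boundary. By (2), almost every orbit is dense, and the boundary tori are Lyapunov unstable. If $\alpha$ is non-resonant, $f$ has no periodic point and has exactly three ergodic invariant probability measures.

The construction does not depend on the topology of the phase space. Let $M$ be a compact connected manifold of dimension $m$, possibly with boundary, and let $\mu$ be a probability measure on $M$ with a smooth positive density.

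\begin{Main}\label{mainB}
Assume that $m\geq3$, and let $S$ be an effective smooth action of $\T^k$ on $M$ that preserves $\mu$, with $1\leq k\leq m-1$. There is a closed $S$-invariant set $Z$ of measure zero, containing $\pa M$ and all points with non-trivial stabilizer, with the following property. For any $\alpha\in\R^k$, every $C^\infty$ neighborhood of $S_\alpha$ contains a $\mu$-preserving $C^\infty$ diffeomorphism $f$ such that
\begin{enumerate}
\item $f$ has the same infinite jet as $S_\alpha$ at every point of $Z$;
\item $f$ is weakly mixing;
\item $\mu$ is the only $f$-invariant probability measure that gives no mass to $Z$.
\end{enumerate}
If $\alpha$ is non-resonant, the periodic points of $f$ are exactly the fixed points of the action.
\end{Main}

\begin{Rem}
Take for $M$ the unit ball of $\C^k$, $k\geq2$. Every non-resonant linear rotation, Diophantine or not, is then a limit of weakly mixing volume preserving diffeomorphisms whose only periodic point is the origin, and which have the jet of the rotation at the origin and on the sphere. For $k=1$ this is excluded by Herman's theorem, so the assumption $m\geq3$ cannot be removed.
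\end{Rem}

\begin{Rem}
For circle actions and $m\geq3$, Theorem \ref{mainB} gives weakly mixing maps with prescribed boundary rotation without the Liouville assumption of \cite{FS1}. The maps of \cite{FS1} are limits of conjugates of $S_\alpha$. We do not claim this for ours, which are limits of conjugates of twist maps.
\end{Rem}

\begin{Rem}
By (1) of Theorem \ref{mainA}, two copies of $f$ can be glued along a boundary component. This gives a Diophantine torus that is isolated and unstable on both sides. Suspension gives ergodic volume preserving flows with Diophantine boundary tori in every dimension at least four.
\end{Rem}

Our starting point is the key idea of \cite{FS2}, which goes back to \cite{EFK}. One lets the frequency depend on an action variable, along a staircase that is flat at the Diophantine value and on each step of which some frequencies are constant and far from Diophantine. On each step one can then use the conjugation method of Anosov and Katok \cite{AK}, in the Baire category form of Fathi and Herman \cite{FH}.

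In \cite{EFK,FS2} the action that parametrizes the staircase stays constant, or stays within one step. Here it is the only action, and orbits must cross all the steps. The new ingredients are a staircase that is \emph{balanced}, in the sense that each step has zero mean, and the fact that a twist of zero mean can be \emph{erased} by an arbitrarily small perturbation followed by a conjugation (Lemma \ref{lem.erase}). Erasing a twist in one angle leaves a twist in another angle, which is erased together with the next step. Diffeomorphisms of the annulus with exactly three ergodic measures, for Liouville angles, were constructed by Fayad and Katok \cite{FKa}. The passage to a general manifold through an open cell of full measure is classical; see \cite{An,K}.

\section{Notations}

\noindent --We write $\T=\R/\Z$, and $e_1,\dots,e_n$ for the canonical basis of $\R^n$. Throughout, $n\geq2$. Integrals and volumes on $\T^n\times[0,1]$ refer to Lebesgue measure.

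\noindent --A vector $\alpha\in\R^n$ is non-resonant if $\langle k,\alpha\rangle\notin\Z$ for all $k\in\Z^n\setminus\{0\}$. It is Diophantine if there are $\gamma,\tau>0$ such that $\operatorname{dist}(\langle k,\alpha\rangle,\Z)\geq\gamma|k|^{-\tau}$ for all such $k$.

\noindent --For a smooth $\R^n$-valued function $\Omega$ of $r$, we set $T_\Omega(\theta,r)=(\theta+\Omega(r),r)$.

\noindent --For an open interval $I\subset(0,1)$, $\cC(I)$ is the space of real smooth functions with compact support in $I$ and \emph{zero integral}. Likewise, $\cC(\T^n\times I)$ is the space of complex smooth functions with compact support in $\T^n\times I$ and zero integral.

\noindent --$\cU(I)$ is the group of volume preserving smooth diffeomorphisms of $\T^n\times I$ with compact support. Its elements are extended by the identity outside $\T^n\times I$.

\noindent --$\|\cdot\|_s$ is the $C^s$ norm, and $d_s$ is the $C^s$ distance between maps.

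\noindent --Birkhoff averages are denoted by $A^f_N\varphi=\frac1N\sum_{i=0}^{N-1}\varphi\circ f^i$.

\section{Balanced staircases and generic weak mixing}

\subsection{The case of $\T^n\times[0,1]$}\label{sec.stair}

Fix open intervals $I_1,I_2,\dots$ with $\overline{I_j}\subset I_{j+1}$ and $\bigcup_jI_j=(0,1)$. Fix functions $b_j\in\cC(I_{j+1})$ with $b_j=1$ on $I_j$. Since $b_j$ has zero integral, it is negative somewhere in $I_{j+1}\setminus I_j$. Let $v_j=e_1$ for $j$ odd and $v_j=e_2$ for $j$ even, so that $v_{j+2}=v_j$.

Let $\alpha\in\R^n$, and let $(\delta_j)$ be a sequence of positive numbers decreasing to zero. Choose rational numbers $p_j$ with $|p_j-\langle\alpha,v_j\rangle|\leq\delta_j/2$. Then $|p_j-p_{j+2}|\leq\delta_j$. Define
\begin{equation}\label{eq.stair}
\Omega_j(r)=\alpha+\sum_{i\geq j}(p_i-p_{i+2})\,b_i(r)\,v_i .
\end{equation}

\begin{prop}\label{prop.stair}
Let $s\in\N$ and $\eps>0$. If $(\delta_j)$ decreases fast enough, then $\|\Omega_1-\alpha\|_s\leq\eps$ and, for every $j\geq1$:
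\begin{itemize}
\item[(a)] $\Omega_j-\alpha$ is smooth on $[0,1]$, flat at $0$ and $1$, and has zero integral;
\item[(b)] on $I_j$, $\Omega_j$ is equal to a constant vector $\omega^j$ whose first two coordinates are rational;
\item[(c)] $\Omega_j=\Omega_{j+1}+w_jv_j$ with $w_j\in\cC(I_{j+1})$.
\end{itemize}
\end{prop}

\begin{proof}
Take $\delta_i\|b_i\|_{i+s}\leq2^{-i}\eps$. The series \eqref{eq.stair} then converges in $C^\infty([0,1])$. Each of its terms has zero integral and vanishes near $0$ and $1$. This gives the estimate and (a). On $I_j$ we have $b_i=1$ for all $i\geq j$, and the series telescopes. Its sum $\omega^j$ has coordinate $p_j$ along $v_j$ and coordinate $p_{j+1}$ along $v_{j+1}$. Finally, (c) holds with $w_j=(p_j-p_{j+2})b_j$.
\end{proof}

We consider the classes of maps
\begin{equation}\label{eq.class}
\cH_j=\left\{\Psi\circ T_{\Omega_j+wv_{j+1}}\circ\Psi^{-1}\ \middle|\ \Psi\in\cU(I_j),\ w\in\cC(I_j)\right\}.
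\end{equation}
Over $I_j$, an element of $\cH_j$ is conjugate to a map that twists in the direction $v_{j+1}$ only and has a constant rational frequency in the direction $v_j$. Let $\overline\cH$ be the closure of $\bigcup_j\cH_j$ in the group of volume preserving $C^\infty$ diffeomorphisms of $\T^n\times[0,1]$. It is a Baire space, and it contains $T_{\Omega_1}$.

\begin{theo}\label{theo.gdelta}
Let $\cD$ be the set of $f\in\overline\cH$ that are weakly mixing and such that the restriction to $\T^n\times(0,1)$ of every $f$-invariant probability measure is a multiple of the volume. Then $\cD$ contains a dense $G_\delta$ subset of $\overline\cH$.
\end{theo}

\begin{proof}[Proof that Theorem \ref{theo.gdelta} implies Theorem \ref{mainA}]
By Proposition \ref{prop.stair} we can assume that $T_{\Omega_1}$ lies in a given open neighborhood of $R_\alpha$. This neighborhood then contains some $f\in\cD$, which satisfies (2) and (3). Property (1) is a closed condition and holds on each $\cH_j$ by (a). So it holds for $f$.

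To prove (4), let $g=\Psi\circ T_\Omega\circ\Psi^{-1}\in\cH_j$. Since $\Psi$ has compact support, it acts trivially on the fundamental group. Hence the $\theta$-component of a lift of $\Psi$ is $\theta+u(\theta,r)$, with $u$ periodic in $\theta$. Conjugating the lift $(\theta,r)\mapsto(\theta+\Omega(r),r)$ by this lift, we get a lift of $g$ whose displacement $D$ in the $\theta$-variables satisfies
$$
D\circ\Psi=\Omega+u\circ T_\Omega-u .
$$
Thus $D=\alpha$ on the boundary, and $\int D=\int_0^1\Omega=\alpha$. These two properties pass to uniform limits, so they hold for the displacement $D$ of a lift of $f$. Every $f$-invariant probability measure $\nu$ is the sum of a multiple of the volume and a measure on the boundary. Therefore $\int D\,d\nu=\alpha$ for all such $\nu$, which implies that $A_N^fD\to\alpha$ uniformly.
\end{proof}

\subsection{Manifolds with a torus action}\label{sec.general}

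Let $M$, $\mu$ and $S$ be as in Theorem \ref{mainB}, and put $n=m-1$. We use the following coordinates, constructed in Section \ref{sec.M}.

\begin{prop}\label{prop.chart}
There exist an $S$-invariant open set $U\subset M\setminus\pa M$ of full measure and a diffeomorphism from $U$ onto $\T^n\times(0,1)$ that sends $\mu$ to Lebesgue measure and $S$ to the action by translations on the first $k$ angles.
\end{prop}

We identify $U$ with $\T^n\times(0,1)$, and $\alpha\in\R^k$ with $(\alpha,0)\in\R^n$. We set $Z=M\setminus U$, and we define $\Omega_j$ by \eqref{eq.stair}. The vector fields $b_i(r)v_i\cdot\pa_\theta$ have compact support in $U$, so they are smooth on $M$. We take $(\delta_i)$ decreasing so fast that, in addition,
$$
V=\sum_{i\geq1}(p_i-p_{i+2})\,b_i(r)\,v_i\cdot\pa_\theta
$$
converges in the $C^\infty$ topology of $M$. The field $V$ is flat on $Z$, and it can be made as small as we like.

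On $U$, the map $T_{\Omega_1}$ is the composition of $S_\alpha$ with the time-one map of $V$. So it extends to a $\mu$-preserving diffeomorphism of $M$, close to $S_\alpha$, with the jet of $S_\alpha$ on $Z$. Every map in \eqref{eq.class} agrees with $T_{\Omega_1}$ outside a compact subset of $U$, and hence also extends to $M$ with this jet on $Z$. Let $\overline\cH_M$ be the closure of $\bigcup_j\cH_j$ in the group of $\mu$-preserving $C^\infty$ diffeomorphisms of $M$.

\begin{theo}\label{theo.gdeltaM}
Let $\cD_M$ be the set of $f\in\overline\cH_M$ that are weakly mixing and such that the restriction to $U$ of every $f$-invariant probability measure is a multiple of $\mu$. Then $\cD_M$ contains a dense $G_\delta$ subset of $\overline\cH_M$.
\end{theo}

\begin{proof}[Proof that Theorem \ref{theo.gdeltaM} implies Theorem \ref{mainB}]
The action is free on $U$, so $Z$ contains $\pa M$ and all points with non-trivial stabilizer. Any $f\in\cD_M$ satisfies (1)--(3), and $f$ can be taken arbitrarily close to $T_{\Omega_1}$, hence to $S_\alpha$. By (3), there is no periodic orbit in $U$. On $Z$ we have $f=S_\alpha$. If $\alpha\in\R^k$ is non-resonant, then $N\alpha$ generates a dense subgroup of $\T^k$ for every $N\geq1$. So a periodic point of $S_\alpha$ is fixed by the whole action.
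\end{proof}

\section{Proof for the case of $\T^n\times[0,1]$}

One step of the scheme is contained in the following proposition. It trades a twist along $e_1$ for a twist along $e_2$, and it takes care of one test function on the way.

\begin{prop}\label{prop.step}
Let $I\subset(0,1)$ be an open interval, and let $\omega\in\R^n$ with $\omega_2\in\Q$. Let $w\in\cC(I)$, $\varphi\in\cC(\T^n\times I)$, $s\in\N$ and $\eps>0$. There exist $\Psi\in\cU(I)$, $\beta\in\cC(I)$ and $N,N'\geq1$ such that the diffeomorphism $f=\Psi\circ T_{\omega+\beta e_2}\circ\Psi^{-1}$ of $\T^n\times I$ satisfies
\begin{enumerate}
\item $d_s(f,T_{\omega+we_1})<\eps$,
\item $\|A_N^f\varphi\|_0<\eps$,
\item $\left|\int\varphi\circ f^{N'}\cdot\overline\varphi\,\right|<\eps$.
\end{enumerate}
\end{prop}

By symmetry, the proposition also holds with the indices $1$ and $2$ exchanged.

\begin{proof}[Proof of Theorem \ref{theo.gdelta}]
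For $\varphi\in\cC(\T^n\times(0,1))$ and $\eps>0$, let $\cD(\varphi,\eps)$ be the set of $f\in\overline\cH$ for which there exist $N,N'\geq1$ satisfying (2) and (3) on $\T^n\times[0,1]$. This set is open. We show that it is dense.

Let $f_0=\Psi_0\circ T_{\Omega_j+wv_{j+1}}\circ\Psi_0^{-1}\in\cH_j$, and assume first that $\varphi$ is supported in $\T^n\times I_j$. By (b) of Proposition \ref{prop.stair}, we can apply Proposition \ref{prop.step} on $I_j$, to the vector $\omega^j$ and the function $\varphi\circ\Psi_0$, with $(v_{j+1},v_j)$ in the role of $(e_1,e_2)$. We obtain $\Psi\in\cU(I_j)$ and $\beta\in\cC(I_j)$ such that
$$
f=(\Psi_0\circ\Psi)\circ T_{\Omega_j+\beta v_j}\circ(\Psi_0\circ\Psi)^{-1}
$$
is as close to $f_0$ as we like, and equal to $f_0$ outside $\T^n\times I_j$. By (c),
$$
\Omega_j+\beta v_j=\Omega_{j+1}+(w_j+\beta)v_{j+2},\qquad w_j+\beta\in\cC(I_{j+1}).
$$
Hence $f\in\cH_{j+1}$. The complement of $\T^n\times I_j$ is invariant and $\varphi$ vanishes there, so $f\in\cD(\varphi,\eps)$.

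Taking $\varphi=0$, we see that $\cH_j$ lies in the closure of $\cH_{j+1}$. For a general $\varphi$, we can thus first approximate $f_0$ by an element of $\cH_{j'}$, with $j'$ so large that $\varphi$ is supported in $\T^n\times I_{j'}$. The density follows.

Choose a sequence $\varphi_i\in\cC(\T^n\times(0,1))$ that is uniformly dense among the continuous functions with compact support in $\T^n\times(0,1)$ and zero integral. It is also dense in the space $L^2_0$ of square integrable functions with zero integral. Let $f$ belong to the dense $G_\delta$ set
$$
\bigcap_{i,l\geq1}\cD(\varphi_i,1/l).
$$

If $\nu$ is an $f$-invariant probability measure, then $\int\varphi_i\,d\nu=\int A_N^f\varphi_i\,d\nu$ for all $N$. By (2), $\int\varphi_i\,d\nu=0$ for all $i$. So the restriction of $\nu$ to $\T^n\times(0,1)$ is a multiple of the volume.

Suppose that $f$ has an eigenfunction $u\in L^2_0$ of norm one. Choose $i$ with $\|\varphi_i-u\|_{L^2}<1/10$. Then $|\int\varphi_i\circ f^{N'}\cdot\overline{\varphi_i}|>1/2$ for all $N'$, which contradicts (3). Hence $f$ is weakly mixing, and $f\in\cD$.
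\end{proof}

It remains to prove Proposition \ref{prop.step}. This is done with two lemmas. The first one erases the twist along $e_1$ and leaves a large region on which the map is conjugate to a translation. The second one is an Anosov--Katok conjugation inside that region.

\begin{Lem}\label{lem.erase}
Let $I,\omega,w,s,\eps$ be as in Proposition \ref{prop.step}, and let $K\subset I$ be compact. There exist an open interval $I'\supset K$ with $\overline{I'}\subset I$, a map $\Psi\in\cU(I')$, and a function $\beta\in\cC(I)$ equal to a rational constant on $I'$, such that
$$
d_s\left(\Psi\circ T_{\omega+\beta e_2}\circ\Psi^{-1},\,T_{\omega+we_1}\right)<\eps .
$$
\end{Lem}

\begin{Lem}\label{lem.equi}
Let $I\subset(0,1)$ be an open interval, $\varphi\in\cC(\T^n\times I)$, $q\geq1$ and $\eps>0$. There exists $g\in\cU(I)$ that commutes with every translation $R_\vartheta$ such that $q\vartheta_2\in\Z$, and satisfies
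$$
\left|\int_\T\varphi\circ g(\theta,r)\,d\theta_2\right|<\eps
$$
for all values of $r$ and of the angles other than $\theta_2$.
\end{Lem}

\begin{proof}[Proof of Proposition \ref{prop.step}]
We assume $\eps<1$. Let $K\subset I$ be a compact set such that $\varphi$ is supported in $\T^n\times K$. Lemma \ref{lem.erase}, applied with $\eps/2$, gives $I'$, $\Psi_1$ and $\beta_1$. On $I'$, the vector $\omega+\beta_1e_2$ is a constant $\vartheta$, with $q\vartheta_2\in\Z$ for some $q\geq1$. Since $\Psi_1\in\cU(I')$, we have $\varphi\circ\Psi_1\in\cC(\T^n\times I')$. We apply Lemma \ref{lem.equi} on $I'$ to this function, with $\eps/3$, and get $g\in\cU(I')$ that commutes with $T_{\omega+\beta_1e_2}$.

Put $\Psi=\Psi_1\circ g$ and $\chi=\varphi\circ\Psi$. Let $K'\subset I'$ be a compact interval such that $\chi$ is supported in $\T^n\times K'$. Choose $\gamma\in\cC(I')$ with $\gamma>0$ and $\gamma'>0$ on $K'$. For $t>0$, set
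$$
\beta=\beta_1+t\gamma,\qquad T=T_{\omega+\beta e_2},\qquad f=\Psi\circ T\circ\Psi^{-1}.
$$
As $t\to0$, $f$ converges to $\Psi_1\circ T_{\omega+\beta_1e_2}\circ\Psi_1^{-1}$ in the $C^\infty$ topology. So (1) holds for small $t$. It is enough to prove (2) and (3) with $(T,\chi)$ in place of $(f,\varphi)$.

Write $\chi=\sum_{k\in\Z^n}\chi_k(r)e^{2\pi i\langle k,\theta\rangle}$. The $\chi_k$ are supported in $K'$, and $\sum_k\|\chi_k\|_0<\infty$. Over $K'$, composition with $T$ multiplies the term of index $k$ by $e^{2\pi i\lambda_k(r)}$, where
$$
\lambda_k(r)=\langle k,\vartheta\rangle+tk_2\gamma(r).
$$
Let $\chi^*$ be the sum of the terms with $k_2=0$. It is the average of $\chi$ in $\theta_2$, so $\|\chi^*\|_0\leq\eps/3$.

Choose a finite set $\Lambda\subset\{k_2\neq0\}$ such that the terms with $k_2\neq0$ and $k\notin\Lambda$ have total norm less than $\eps/3$. This set does not depend on $t$. The function $\gamma$ is bounded and does not vanish on $K'$. Hence, for $t>0$ small, we have $\lambda_k(r)\notin\Z$ for all $k\in\Lambda$ and $r\in K'$, whether or not $\langle k,\vartheta\rangle$ is an integer. Fix such a $t$. By compactness, the Birkhoff averages of the terms indexed by $\Lambda$ tend to zero uniformly. This gives (2) for large $N$.

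Finally,
$$
\int\chi\circ T^{N'}\cdot\overline\chi=\sum_k\int_{K'}|\chi_k(r)|^2e^{2\pi iN'\lambda_k(r)}\,dr .
$$
If $k_2\neq0$, then $\lambda_k'$ does not vanish on $K'$, and the term of index $k$ tends to zero as $N'\to\infty$ by the Riemann--Lebesgue lemma. The terms with $k_2=0$ contribute at most $\|\chi^*\|_{L^2}^2\leq\eps^2/9$. By dominated convergence, (3) holds for large $N'$.
\end{proof}

Both lemmas rest on the following statement about the annulus $\T\times I$, with coordinates $(\psi,r)$. A function of $r$ is regarded as a function on the annulus.

\begin{SubLem}\label{sublem}
Let $I\subset(0,1)$ be an open interval, and let $w$ be a smooth complex function with compact support in $I$ and zero integral. Let $q\geq1$, $s\geq0$ and $\eps>0$. There exist a smooth function $c$ and an area preserving smooth diffeomorphism $h$, both with compact support in $\T\times I$, such that
\begin{itemize}
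\item $\|c\|_s<\eps$, and $c$ is real if $w$ is real;
\item $c$ is invariant under the rotation $\psi\mapsto\psi+1/q$, and $h$ commutes with this rotation;
\item for every $r\in I$,
\begin{equation}\label{eq.zero}
\int_\T(w+c)\circ h(\psi,r)\,d\psi=0 .
\end{equation}
\end{itemize}
\end{SubLem}

It is important that \eqref{eq.zero} holds exactly and for \emph{all} $r$. We will foliate the annulus by closed curves that cross the support of $w$ along very steep segments. A curve that crosses it completely sees the integral of $w$, which is zero. The first and the last curves to meet the support enter it only with a thin tip, and they see a small non-zero average. We cancel this error by a function $c$ placed in two fixed rectangles, where these curves are horizontal and evenly spaced. There the foliation does not depend on the steepness, and this is why $c$ is small with all its derivatives.

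\begin{proof}[Proof of Sublemma \ref{sublem}]
It is enough to treat $q=1$, with an $h$ that preserves the segment $\{0\}\times I$. Indeed, we can then lift $c$ and $h$ by the covering $(\psi,r)\mapsto(q\psi,r)$. The lift of $h$ that preserves $\{0\}\times I$ has compact support, and the norm of $c$ is multiplied by at most $q^s$. We extend $w$ by zero to $\R$.

\medskip
\noindent{\bf Step 1. A steep tent function.} Fix a smooth function $\rho$ on $\R$ with $\rho(y)=|y|$ for $|y|\geq1$ and $0\leq\rho\leq1$ on $[-1,1]$. Define the smooth functions
$$
G_-(t)=\int_\R w(t-\rho(y))\,dy,\qquad G_+(t)=\int_\R w(t+\rho(y))\,dy .
$$
Recall that $w$ is supported in $(0,1)$. If $t\leq0$, then $G_-(t)=0$. If $t\geq2$, only the points with $|y|\geq1$ contribute, and $G_-(t)=2\int w=0$. So $G_-$ is supported in $[0,2]$. In the same way, $G_+$ is supported in $[-1,1]$.

For $\lambda\geq24$, define a smooth function $a$ on $\T$ by
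$$
a(\psi)=\begin{cases}
\rho(\lambda\psi)&\text{if }|\psi|\leq1/3,\\
\lambda/2-\rho(\lambda(\psi-1/2))&\text{if }|\psi-1/2|\leq1/3.
\end{cases}
$$
Where the two arcs overlap, both formulas give $\lambda\operatorname{dist}(\psi,\Z)$. We have $a\geq\lambda/3$ outside the first arc, and $a\leq\lambda/6$ outside the second one. We claim that for all $t\in\R$,
\begin{equation}\label{eq.tent}
\int_\T w(t-a(\psi))\,d\psi=\frac1\lambda\big(G_-(t)+G_+(t-\lambda/2)\big).
\end{equation}
Assume that $t\leq\lambda/4$. The integrand on the left vanishes unless $a(\psi)<\lambda/4$, so only the first arc contributes. The integrand defining $G_-(t)$ vanishes for $|y|\geq\lambda/3$. The substitution $y=\lambda\psi$ therefore shows that the left side is $G_-(t)/\lambda$, while $G_+(t-\lambda/2)=0$.

Assume that $t\geq\lambda/4$. The integrand vanishes unless $a(\psi)>\lambda/4-1>\lambda/6$, so only the second arc contributes. The integrand defining $G_+(t-\lambda/2)$ vanishes for $|y|\geq\lambda/3$. So the left side is $G_+(t-\lambda/2)/\lambda$, while $G_-(t)=0$. This proves \eqref{eq.tent}.

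\medskip
\noindent{\bf Step 2. The foliation.} Fix disjoint compact intervals $B_-<E<B_+$ in $I$, with non-empty interiors, such that $w$ is supported in $E$. Let $\ell_-$ and $\ell_+$ be the increasing affine maps of $\R$ with $\ell_-(B_-)=[-1,3]$ and $\ell_+(B_+)=[-2,2]$. Fix an increasing diffeomorphism $\zeta:I\to\R$, and put $J=[1/6,1/3]\subset\T$. None of these objects depends on $\lambda$.

There is a smooth function $F$ on $\T\times I$ with $\pa_rF>0$, equal to $\zeta(r)$ outside a compact set, and such that
\begin{equation}\label{eq.F}
F(\psi,r)=\begin{cases}
r+a(\psi)&\text{on }\T\times E,\\
\ell_-(r)&\text{on }J\times B_-,\\
\lambda/2+\ell_+(r)&\text{on }J\times B_+.
\end{cases}
\end{equation}
To see this, note that on $J\times E$ we have $4<r+a(\psi)<\lambda/2-3$. So, for each fixed $\psi_0\in\T$, the values prescribed in \eqref{eq.F} are in increasing order. They extend to a smooth function $F_0(r)$ with $F_0'>0$ that is equal to $\zeta$ near the ends of $I$. Let $\kappa$ be a smooth function with compact support in $I$, equal to $1$ on $E$ and to $0$ on $B_\pm$. The function
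$$
F_0(r)+\big(a(\psi)-a(\psi_0)\big)\kappa(r)
$$
has all the required properties for $\psi$ in a small arc around $\psi_0$. (If $\psi_0\notin J$, we take this arc disjoint from $J$.) The properties are preserved by convex combinations, so a finite partition of unity in $\psi$ gives $F$.

Each level set $\{F=t\}$, $t\in\R$, is the graph of a function $r=\xi(\psi,t)$. The function $\xi$ is smooth, $\pa_t\xi>0$, and $\xi=\zeta^{-1}(t)$ for large $|t|$. For a function $u$ on the annulus, set
$$
L_t(u)=\int_\T u(\psi,\xi(\psi,t))\,\pa_t\xi(\psi,t)\,d\psi .
$$
By \eqref{eq.F}, we have $\xi(\psi,t)\in E$ if and only if $t-a(\psi)\in E$, and in that case $\xi=t-a(\psi)$ and $\pa_t\xi=1$. Hence $L_t(w)$ is given by \eqref{eq.tent}.

\medskip
\noindent{\bf Step 3. The correction.} Fix a smooth real function $b$ on $\T$, supported in $J$, with integral $1$. Define
$$
c(\psi,r)=-\frac{b(\psi)}{\lambda}\Big(\ell_-'\,G_-(\ell_-(r))+\ell_+'\,G_+(\ell_+(r))\Big).
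$$
The two terms are supported in $J\times B_-$ and $J\times B_+$. On the first rectangle, $\xi=\ell_-^{-1}(t)$ and $\pa_t\xi=1/\ell_-'$. On the second one, $\xi=\ell_+^{-1}(t-\lambda/2)$ and $\pa_t\xi=1/\ell_+'$. It follows that
$$
L_t(c)=-\frac1\lambda\big(G_-(t)+G_+(t-\lambda/2)\big).
$$
Thus $L_t(w+c)=0$ for all $t$. The function $\lambda c$ does not depend on $\lambda$, so we can fix $\lambda$ large enough to have $\|c\|_s<\eps$.

\medskip
\noindent{\bf Step 4. Action-angle coordinates.} Put
$$
y(t)=\int_\T\xi(\psi,t)\,d\psi,\qquad x(\psi,t)=\frac1{y'(t)}\int_0^\psi\pa_t\xi(\psi',t)\,d\psi' .
$$
The maps $(\psi,t)\mapsto(\psi,\xi)$ and $(\psi,t)\mapsto(x,y)$ are diffeomorphisms from $\T\times\R$ onto $\T\times I$. Both have Jacobian $\pa_t\xi$, and they coincide for large $|t|$. Hence $h:(x,y)\mapsto(\psi,\xi)$ is an area preserving diffeomorphism with compact support. It preserves $\{0\}\times I$, and
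$$
\int_\T(w+c)\circ h(x,y(t))\,dx=\frac{L_t(w+c)}{y'(t)}=0 . \qedhere
$$
\end{proof}

In the two proofs below we write $\psi=\theta_2$, and we denote by $\theta'\in\T^{n-1}$ the other angles. To a diffeomorphism $h$ of the annulus we associate the map $H(\theta',\psi,r)=(\theta',h(\psi,r))$. If $h$ is given by Sublemma \ref{sublem}, then $H\in\cU(I)$, and $H$ commutes with $R_\vartheta$ whenever $q\vartheta_2\in\Z$.

\begin{proof}[Proof of Lemma \ref{lem.erase}]
Let $q$ be the denominator of $\omega_2$. Sublemma \ref{sublem} gives $c$ and $h$, and we take $c$ so small that the composition of $R_\omega$ with the time-one map of $(w+c)\pa_{\theta_1}$ is at $C^s$ distance less than $\eps/2$ from $T_{\omega+we_1}$.

Choose an open interval $I'\supset K$, with $\overline{I'}\subset I$, such that $w$, $c$ and $h$ have compact support in $\T\times I'$. Choose $\beta_0\in\cC(I)$ with $\beta_0=1$ on $I'$, and let $Y=\beta_0(r)\pa_\psi$.

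The function $u=(w+c)\circ h$ is $1/q$-periodic in $\psi$, and by \eqref{eq.zero} it has zero mean on every circle $\T\times\{r\}$. Therefore
$$
P(\psi,r)=\int_0^\psi u(\psi',r)\,d\psi'
$$
is smooth, $1/q$-periodic in $\psi$, and compactly supported in $\T\times I'$. For a rational number $t>0$, define
$$
\Gamma_t(\theta,r)=\big(\theta+t^{-1}P(\psi,r)e_1,\ r\big),\qquad\Psi=H\circ\Gamma_t .
$$
Then $\Psi\in\cU(I')$, and $\Psi$ commutes with $R_\omega$. Since $\beta_0=1$ on the support of $u$, we have $(\Gamma_t)_*(tY)=u\,\pa_{\theta_1}+tY$, and so
\begin{equation}\label{eq.push}
\Psi_*(tY)=(w+c)\,\pa_{\theta_1}+t\,H_*Y .
\end{equation}
Let $\beta=t\beta_0$. The map $T_{\omega+\beta e_2}$ is the composition of $R_\omega$ with the time-one map of $tY$. Hence $\Psi\circ T_{\omega+\beta e_2}\circ\Psi^{-1}$ is the composition of $R_\omega$ with the time-one map of the field \eqref{eq.push}. Although $\Psi$ is very large when $t$ is small, the field $H_*Y$ does not depend on $t$. The lemma follows by taking $t$ small enough.
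\end{proof}

\begin{proof}[Proof of Lemma \ref{lem.equi}]
Let
$$
\widehat\varphi(\psi,r)=\int_{\T^{n-1}}\varphi(\theta',\psi,r)\,d\theta',\qquad w(r)=\int_\T\widehat\varphi(\psi,r)\,d\psi .
$$
The function $w$ has compact support in $I$ and zero integral. Choose a multiple $Q$ of $q$ such that
$$
\widehat\varphi_Q(\psi,r)=\frac1Q\sum_{i=0}^{Q-1}\widehat\varphi(\psi+i/Q,r)
$$
satisfies $\|\widehat\varphi_Q-w\|_0<\eps/3$. Apply Sublemma \ref{sublem} to $w$, with $Q$, $s=0$ and $\eps/3$. Since $h$ commutes with the rotation by $1/Q$, the functions $\widehat\varphi\circ h$ and $\widehat\varphi_Q\circ h$ have the same mean on each circle $\T\times\{r\}$. By \eqref{eq.zero}, the function $\chi=\varphi\circ H$ thus satisfies, for all $r$,
\begin{equation}\label{eq.mean}
\left|\int_{\T^n}\chi(\theta,r)\,d\theta\right|\leq\|\widehat\varphi_Q-w\|_0+\|c\|_0<\frac{2\eps}3 .
\end{equation}

It remains to spread the $\psi$-circles over the tori $\T^n\times\{r\}$. Let $\kappa(r)$ be a smooth function with compact support in $I$, equal to $1$ on the support of $\chi$. Let $\ell\in\R^{n-1}$ satisfy $\langle k',\ell\rangle\neq0$ for all $k'\in\Z^{n-1}\setminus\{0\}$. For $L>0$, define
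$$
\sigma_L(\theta',\psi,r)=\big(\theta'+L\kappa(r)\sin(2\pi q\psi)\,\ell,\ \psi,\ r\big).
$$
The map $g=H\circ\sigma_L$ belongs to $\cU(I)$ and commutes with the required translations. Expanding $\chi$ in Fourier series, we get
$$
\int_\T\varphi\circ g\,d\psi=\sum_{k',k_2}\chi_{k',k_2}(r)\,e^{2\pi i\langle k',\theta'\rangle}\int_\T e^{2\pi i\left(k_2\psi+L\langle k',\ell\rangle\sin2\pi q\psi\right)}\,d\psi .
$$
The terms with $k'=0$ add up to the mean in \eqref{eq.mean}. For $k'\neq0$, the last integral tends to zero as $L\to\infty$, by the Riemann--Lebesgue lemma, because $\psi\mapsto\sin2\pi q\psi$ sends Lebesgue measure to an absolutely continuous measure. Since $\sum\|\chi_{k',k_2}\|_0<\infty$, the terms with $k'\neq0$ add up to less than $\eps/3$ for large $L$, uniformly in $(\theta',r)$.
\end{proof}

\section{Proofs for a general manifold}\label{sec.M}

\begin{proof}[Proof of Theorem \ref{theo.gdeltaM}]
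In the proof of Theorem \ref{theo.gdelta}, each perturbation is supported in one of the compact sets $\T^n\times\overline{I_j}\subset U$, fixed before the perturbation is chosen. On such a set, the $C^\infty$ topology of $M$ is the one given by the coordinates $(\theta,r)$. The test functions have compact support in $U$, so they are continuous on $M$. They are dense in $L^2_0(M,\mu)$ because $\mu(U)=1$. The same proof therefore applies, with $M$ and $\overline\cH_M$ in place of $\T^n\times[0,1]$ and $\overline\cH$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop.chart}]
Let $M_0$ be the set of interior points of $M$ with trivial stabilizer. The action is effective and $\T^k$ is abelian, so $M_0$ is the union of the principal orbits in the interior. By the principal orbit theorem \cite[Chapter IV]{Br}, $M_0$ is open, its complement in the interior is a countable union of submanifolds of positive codimension, and $M_0\to B=M_0/\T^k$ is a principal bundle over a connected manifold of dimension $l=m-k\geq1$.

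Choose a complete Riemannian metric on $B$. The complement of the cut locus of a point is an open set of full measure. It is diffeomorphic to a star-shaped open subset of $\R^l$, hence to $\R^l$. The bundle is trivial over this set.

Next, $\R^l$ contains an open set of full measure diffeomorphic to $\T^{l-1}\times\R$. This is clear for $l=1$. It follows in general by induction, since $(\R^2\setminus\{0\})\times\R^{l-2}$ is diffeomorphic to $\T\times\R^{l-1}$.

We have obtained an invariant open set $U$ of full measure, equivariantly diffeomorphic to $\T^k\times(\T^{l-1}\times(0,1))$. Since $\mu$ is invariant, it is the product of Haar measure on $\T^k$ with a smooth positive probability density on $\T^{l-1}\times(0,1)$. By a theorem of Greene and Shiohama \cite{GS}, two positive smooth volume forms with the same finite total mass on a connected oriented non-compact manifold are related by a diffeomorphism. We use it to send this density to Lebesgue measure. As $k+l-1=n$, the proposition is proved.
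\end{proof}

\end{document}
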